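\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zt}{\widetilde{\mathbb{Z}}^d}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\PI}{\mathbb{P}_{\mathrm{IIC}}}
\newcommand{\EI}{\mathbb{E}_{\mathrm{IIC}}}

\begin{document}

\title[Failure of the Alexander--Orbach conjecture]{Chemical distance and failure of the Alexander--Orbach conjecture for metric graph Gaussian free fields below six dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

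\maketitle

\begin{abstract}
We prove that for the Gaussian free field on the metric graph of $\Z^d$, $d\in\{3,4,5\}$, two points at distance $N$ in the same sign cluster are typically joined inside it by a path of length $O(N^{\zeta})$, where $\zeta<\frac{d+2}{4}$. The value $\frac{d+2}{4}$ is half the fractal dimension of the clusters.

As a consequence, intrinsic balls of the incipient infinite cluster grow faster than quadratically, and its lower spectral dimension is strictly larger than $\frac43$. Thus the Alexander--Orbach conjecture, which holds for this model in high dimensions, is false in dimensions three, four and five.
\end{abstract}

\section{Introduction}

In this paper, we study distances and random walks on the critical clusters of the Gaussian free field (GFF) on the metric graph $\Zt$, $d\ge3$. We view $\Zt$ as the union of the unit segments in $\mathbb R^d$ between neighboring lattice points. Let $g$ be the Green's function of simple random walk on $\Z^d$, divided by $2d$. The GFF $\{\phi_v\}_{v\in\Zt}$ is built in two steps:
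\begin{enumerate}
\item[(i)] sample a centered Gaussian family $\{\phi_x\}_{x\in\Z^d}$ with covariance $g$;
\item[(ii)] interpolate along the edges by independent standard Brownian bridges.
\end{enumerate}
Let $\cC$ be the closure of the component of $0$ in $\{\phi>0\}$. We write $|\cdot|$ for the $\ell^\infty$-norm and $B(N):=\{v\in\Zt:|v|\le N\}$. The notation $f\lesssim f'$ means $f\le Cf'$, and $f\asymp f'$ means $f\lesssim f'\lesssim f$.

Lupu \cite{Lupu} showed that the level $0$ is critical, that $\cC$ is almost surely bounded, and that $\mathbb P(z\in\cC)\asymp|z|^{2-d}$. Later work identified $6$ as the upper critical dimension. For $3\le d\le5$ one has \cite{CDone,DPRarm}
\begin{equation}\label{onearm}
\mathbb P\big(\cC\cap\partial B(N)\neq\emptyset\big)\asymp N^{-\frac{d-2}{2}},
\end{equation}
and a cluster of diameter $N$ typically has volume of order $N^{\frac{d+2}{2}}$ \cite{CDiic,DPRvol}. In these dimensions the scaling limit has recently been constructed \cite{CDlim}, and its clusters have dimension $\frac{d+2}2$ \cite{DPRdim}. The incipient infinite cluster (IIC) is the cluster $\cC$ under the local limit
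\[
\PI(\cdot):=\lim_{z\to\infty}\mathbb P(\,\cdot\mid z\in\cC),
\]
see \cite{CDiic,Werner}. All of these results concern the position of a cluster in space. Much less is known about its intrinsic geometry.

\subsection{Chemical distance}
Let $D(0,x)$ be the length of a shortest path from $0$ to $x$ inside $\cC$. For $d>6$, the chemical distance across a box of size $N$ is of order $N^2$ \cite{GJ,GN}. For $3\le d\le5$, Cai and Ding \cite{CDsep} proved that a cluster conditioned to reach $\partial B(N)$ typically has order $N^{\frac d2-1}$ pivotal edges, which gives a lower bound. In the other direction, Werner's switching identity \cite{Werner} places a Brownian excursion inside the cluster. This gives the upper bound $N^2$, and loop erasure improves it to $N^{5/3+o(1)}$ when $d=3$ \cite{LawLERW}. We know of no better upper bounds in the literature. Our first result brings the exponent below $\frac54$, $\frac32$ and $\frac74$ for $d=3,4,5$ respectively.

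\begin{theorem}\label{thm1}
For any $3\le d\le5$, there exist $\zeta\in[1,\frac{d+2}{4})$ and $c>0$ such that for all $z\in\Z^d\setminus\{0\}$ and $t,N\ge1$,
\begin{gather}
\mathbb P\big(D(0,z)>t|z|^{\zeta}\mid z\in\cC\big)\lesssim t^{-c},\label{main1}\\
\EI\big[D(0,\partial B(N))\big]\lesssim N^{\zeta}.\label{main2}
\end{gather}
\end{theorem}

We use a count that resembles the one behind the cut edge estimate of \cite{CDsep} (see also \cite[Section 2]{CDtwo}). There, each place where a second cluster can nearly touch $\cC$ is weighted by the harmonic measure of $\cC$ seen from far away. Our count involves the growing intrinsic ball instead of the whole cluster. The proof has three steps.
\begin{enumerate}
\item[(i)] Explore $\cC$ in order of chemical distance. Let $H_x$ be the harmonic measure of the vertex $x$, seen from $z$, at the time when $x$ is found. Then the mean of $\phi_zD(0,z)$ on $\{z\in\cC\}$ equals the mean of $\sum_{x}H_x\phi_x$.
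\item[(ii)] The sum $\sum_x\phi_x^2$ is a volume, while $\sum_xH_x^2$ is controlled by a capacity. The Cauchy--Schwarz inequality therefore gives the exponent $\frac{d+2}4$.
\item[(iii)] This inequality loses a power. A cube in which the field is unusually high carries more than its share of volume, but its contribution to the capacity has a deterministic bound. As in the lower bound for pivotal edges in \cite{CDsep}, we explore partial clusters scale by scale, and we gain a fixed factor at a positive fraction of the scales.
\end{enumerate}

\begin{remark}[related arguments]
The exploration martingale in Step (i) goes back to \cite{LW,DW}. It was used to bound chemical distances in the plane by Ding and Li \cite{DL} and by Ding and Wirth \cite{DW}, and Step (ii) is in the spirit of those papers. Step (iii) is an analogue of the dimension drop for harmonic measure \cite{Bourgain} and of the strict concavity of intersection exponents \cite{LawConc}.
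\end{remark}

\subsection{Spectral dimension}
We regard the IIC as a graph, formed by the lattice points and the full edges that it contains. Let $p_n(0,0)$ be the $n$-step return probability of simple random walk on this graph. Alexander and Orbach \cite{AO} conjectured that for critical percolation the spectral dimension
\[
d_s:=-2\lim_{n\to\infty}\frac{\log p_{2n}(0,0)}{\log n}
\]
equals $\frac43$ in every dimension. Kozma and Nachmias \cite{KN} proved this for Bernoulli percolation in high dimensions, and Ganguly and Nam \cite{GN} did so for the present model (see also \cite{GJ}). Below six dimensions the conjecture is expected to fail. The closest rigorous result that we know of is due to J\'arai and Nachmias \cite{JN}, who showed that the resistance of a critical branching random walk trace is not mean-field when $d\le5$. We prove the failure for the metric graph GFF. Let $\mathcal B(r):=\{x\in\Z^d\cap\cC:D(0,x)\le r\}$.

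\begin{theorem}\label{thm2}
For any $3\le d\le5$, with $\zeta$ as in Theorem \ref{thm1}, $\PI$-almost surely
\begin{gather}
\liminf_{r\to\infty}\frac{\log|\mathcal B(r)|}{\log r}\ge\frac{d+2}{2\zeta}>2,\label{main3}\\
\liminf_{n\to\infty}\frac{-2\log p_{2n}(0,0)}{\log n}\ge\frac{2(d+2)}{d+2+2\zeta}>\frac43.\label{main4}
\end{gather}
\end{theorem}

We do not prove that these limits exist, and we do not estimate the gap $\frac{d+2}4-\zeta$.

\textbf{Statements about constants.} From now on $3\le d\le5$. Positive constants $C,c$ may change from line to line, while numbered constants are fixed. They depend only on $d$ unless we say otherwise.

\textbf{Organization of this paper.} Section \ref{sec2} collects notation and tools. Section \ref{sec3} derives Theorem \ref{thm1} from an estimate for a single cube (Proposition \ref{prop}), which is proved in Section \ref{sec4}. Section \ref{sec5} proves Theorem \ref{thm2}. The appendix contains the proof of a hitting estimate.

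\section{Preliminaries}\label{sec2}

\subsection{Basic notation}
For $x\in\Z^d$ and an integer $\rho\ge1$, let $B_x(\rho):=x+B(\rho)$, and let $B_x^\circ(\rho):=\{v\in\Zt:|v-x|<\rho\}$. We set
\[
a(\rho):=\rho^{-\frac{d-2}{2}}.
\]
Let $X$ be the Brownian motion on $\Zt$, with law $\bP_v$ when started from $v$, and let $T_A$ be its hitting time of $A$. For a compact set $K$, let $g_K$ be the Green's function killed on $K$, normalized so that $g_\emptyset=g$ on $\Z^d$. We have $g(x,y)\asymp(|x-y|+1)^{2-d}$.

Suppose that $K\cap B_x^\circ(2\rho)=\emptyset$. By Harnack's inequality \cite{LL}, the values on $B_x(\rho)$ of a nonnegative function harmonic in $B_x^\circ(2\rho)$ are comparable. Also $g_K(v,x)\asymp\rho^{2-d}$ when $|v-x|=\rho$. Hence the strong Markov property gives
\begin{equation}\label{hit}
\bP_v\big(T_{B_x(\rho)}<T_K\big)\asymp\rho^{d-2}g_K(v,x),\qquad v\notin B_x(\rho).
\end{equation}

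\subsection{Explorations}
We write $P$ and $E$ for $\mathbb P(\,\cdot\mid\phi_0>0)$ and its expectation. An \emph{exploration} starts by revealing $\phi_0$ and declaring $0$ found. In each step it selects, using the information revealed so far, a found vertex and an edge at that vertex. It reveals $\phi$ continuously along this edge until it meets a zero or the other endpoint, which is then found. To \emph{expand} a vertex is to perform this step for all its edges. We use three explorations.
\begin{itemize}
\item The \emph{breadth-first search} expands the found vertices in order of chemical distance from $0$, with a fixed rule for ties. Let $K_i$ be the set revealed after $i$ steps. Let $\bK_r$ be the set revealed when exactly the vertices with $D(0,x)<r$ have been expanded.
\item For a box $U\not\ni0$, we get $\cC[U]$ by expanding all found vertices outside $U$, and no others.
\item We get $\cC_R$ by expanding all found vertices in $B(R)$, and no others.
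\end{itemize}
Conditioning on an explored set always includes the values of $\phi$ on it.

\textbf{Exploration martingale.} Consider any exploration. Let $K(t)$ be the set revealed by time $t$, and let $\cF_t$ be the associated filtration. We use the following standard facts \cite{Lupu,LW,DW}. Given $\cF_t$, the field is the sum of a centered GFF with covariance $g_{K(t)}$ and the function
\[
m_t(v):=\bE_v\big[\phi(X_{T_{K(t)}});\,T_{K(t)}<\infty\big]\ge0 .
\]
For a vertex $x$, the process $m_t(x)$ is a continuous martingale with bracket $s_t(x)-s_0(x)$, where the \emph{clock} $s_t(x)$ is
\begin{equation}\label{clock}
s_t(x):=g(x,x)-g_{K(t)}(x,x)=\bE_x\big[g(X_{T_{K(t)}},x);\,T_{K(t)}<\infty\big].
\end{equation}
In particular, $s_t(x)\lesssim a(\rho)^2$ as long as $K(t)$ avoids $B_x^\circ(\rho)$. The conditional law given $\cF_t$ satisfies the FKG inequality \cite{Pitt}. Once all of $\cC$ is revealed, $m(x)=\phi_x\mathbf 1_{x\in\cC}$. Hence
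\begin{equation}\label{mean}
E[\phi_x\mathbf 1_{x\in\cC}\mid\cF_t]=m_t(x),\qquad E[\phi_x\mathbf 1_{x\in\cC}]=E[\phi_x]\asymp g(0,x).
\end{equation}

\textbf{Size-biased law.} Let $P^x$ have density $\phi_x\mathbf 1_{x\in\cC}/E[\phi_x]$ with respect to $P$. Its density on $\cF_t$ is $m_t(x)/E[\phi_x]$. By Girsanov's theorem, under $P^x$ the process $m_t(x)$ is a three-dimensional Bessel process run with the clock $s_t(x)-s_0(x)$. Moreover, $\phi_0$ has a Rayleigh law under $P^x$ that does not depend on $x$. In particular, $E^x[\phi_x^2]\lesssim1$.

The next lemma is the only place where we use $d\le5$. It extends an estimate of \cite{CDquasi} to positive boundary values, and is proved in Appendix \ref{app}.

\begin{lemma}\label{lemhit}
Let $K$ be the set revealed at a stopping time of an exploration, and let $\cF$ and $m$ be the corresponding $\sigma$-field and function. If $K\cap B_x^\circ(4\rho)=\emptyset$, then
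\[
P\big(\cC\cap B_x(\rho)\neq\emptyset\mid\cF\big)\lesssim m(x)/a(\rho).
\]
\end{lemma}

\subsection{Incipient infinite cluster}
Let $e$ be the equilibrium measure of $B(R+1)$, and set $M_R:=E[\sum_ye(y)\phi_y\mid\cC_R]$. The Gaussian variable $\sum_y e(y)\phi_y$ has variance $O(R^{d-2})$, and $E[M_R]\asymp1$. Let $m$ be the function associated with $\cC_R$. By the standard estimates on hitting distributions \cite[Section 6.5]{LL},
\begin{equation}\label{far}
m(z)\asymp M_R|z|^{2-d}\ \text{ for }|z|\ge4R,\qquad \lim_{z\to\infty}\frac{m(z)}{g(0,z)}=M_R .
\end{equation}
Given $\cC$, the sign of $\phi_z$ is symmetric if $z\notin\cC$. Thus $P(z\in\cC\mid\cC_R)=E[\operatorname{sgn}\phi_z\mid\cC_R]$, which is asymptotic to a constant times $m(z)$ as $z\to\infty$. It follows that for every event $\mathsf A$ determined by $\cC_R$,
\begin{equation}\label{iic}
\PI(\mathsf A)=\lim_{z\to\infty}P^z(\mathsf A)=\frac{E[M_R;\mathsf A]}{E[M_R]} .
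\end{equation}
Let $\mathsf A$ be an increasing event determined by some $\cC_{R'}$. By FKG, $E[\phi_z;\mathsf A\mid\cC_R]\ge m(z)P(\mathsf A\mid\cC_R)$. Letting $z\to\infty$ gives
\begin{equation}\label{fkg}
\PI(\mathsf A\mid\cC_R)\ge P(\mathsf A\mid\cC_R).
\end{equation}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

Fix a vertex $z\ne0$. For a vertex $x\in\cC$ with $D(0,x)=r$, define
\[
H_x:=\bP_z\big(T_{\bK_r}<\infty,\ X_{T_{\bK_r}}=x\big)\,\mathbf 1_{z\notin\bK_r},
\]
and set $H_x:=0$ for $x\notin\cC$. A Brownian motion started outside $\bK_r$ enters it either at a zero of $\phi$ or at a vertex with $D(0,x)=r$. Therefore \eqref{mean} gives
\begin{equation}\label{identity}
P^z\big(\mathsf A,\ D(0,z)>r\big)=\frac1{E[\phi_z]}\,E\Big[\sum_{x:\,D(0,x)=r}H_x\phi_x\,;\ \mathsf A\Big]
\end{equation}
for every integer $r\ge0$ and every event $\mathsf A$ determined by $\bK_r$.

A \emph{cube} of side $\rho=2^i$ is a set $S=x_S+\{0,\dots,\rho-1\}^d$ with $x_S\in\rho\Z^d$. We write $tS:=B_{x_S}(t\rho)$, so that $S\subset1S$.

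\begin{proposition}\label{prop}
There exists $\zeta\in[1,\frac{d+2}4)$ such that for every vertex $z$ and every cube $Q$ of side $R$ with $0,z\notin10Q$,
\[
E\Big[\sum_{x\in Q}H_x\phi_x\Big]\lesssim R^{\zeta+d-2}\,g(0,x_Q)\,g(x_Q,z).
\]
\end{proposition}

We now prove Theorem \ref{thm1} assuming this proposition. The maximal cubes $Q$ with $0,z\notin10Q$ partition the set of vertices at distance more than $10$ from $\{0,z\}$. A maximal cube of side $R$ lies within distance $CR$ of $\{0,z\}$, so there are $O(1)$ of each side. If it meets $B(N)$, then $R\le N$. One of $|x_Q|$ and $|x_Q-z|$ is at least $|z|/2$, and both exceed $R$. Hence $R^{d-2}g(0,x_Q)g(x_Q,z)\lesssim g(0,z)$. Each of the $O(1)$ remaining vertices contributes $E[H_x\phi_x]\lesssim g(0,x)g(x,z)\lesssim g(0,z)$. Summing over the cubes, we get
\begin{equation}\label{boxsum}
E\Big[\sum_{x\in B(N)\cap\Z^d}H_x\phi_x\Big]\lesssim g(0,z)N^\zeta .
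\end{equation}

Take $|z|>N$ and $\mathsf A=\{D(0,\partial B(N))>r\}$ in \eqref{identity}, and sum over $r$. By \eqref{boxsum}, $E^z[D(0,\partial B(N))]\lesssim N^\zeta$. Letting $z\to\infty$ in \eqref{iic} and using Fatou's lemma proves \eqref{main2}.

Now let $|z|\le N$, and let $m$ be the function associated with $\bK_r$. By the strong Markov property, the vertices outside $B(N)$ contribute at most $\bE_z[m(X_{T_{\partial B(N)}})]$ to the sum in \eqref{identity}. By \eqref{mean}, this has mean $O(N^{2-d})$. Since $P^z(D(0,z)>r)$ is nonincreasing in $r$, averaging \eqref{identity} over the radii up to $r$ yields
\begin{equation}\label{tail}
P^z\big(D(0,z)>r\big)\lesssim\frac{N^\zeta}{r}+\Big(\frac{|z|}{N}\Big)^{d-2},\qquad 1\le|z|\le N,\ r\ge1.
\end{equation}
With $r=t|z|^\zeta$ and $N=\lceil t^{1/(2\zeta)}|z|\rceil$, the right-hand side is $O(t^{-c})$.

It remains to remove the size bias. The probability $\mathbb P(z\in\cC\mid\phi_z=u)$ is nondecreasing in $u$. So for $u\in(0,1]$,
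\[
\mathbb P(z\in\cC,\ \phi_z\le u)\lesssim u\,\mathbb P(z\in\cC\mid\phi_z=1)\lesssim u\,\mathbb P(z\in\cC).
\]
Since $E[\phi_z]\asymp\mathbb P(z\in\cC)$, every event $\mathsf A$ satisfies $\mathbb P(\mathsf A\mid z\in\cC)\lesssim u+u^{-1}P^z(\mathsf A)$. Choosing $u=P^z(\mathsf A)^{1/2}$ proves \eqref{main1}. \qed

\section{Proof of Proposition \ref{prop}}\label{sec4}

Fix $Q$ and $z$ as in the proposition. The following definitions involve an integer $\lambda\ge4$, a power of two $L\ge4\lambda$, and numbers $\delta,p\in(0,1)$ and $\Lambda\ge1$.
\begin{itemize}
\item Let $n:=\lfloor\log_LR\rfloor$ and $\rho_j:=RL^{-j}$ for $0\le j\le n$. The cubes of \emph{level} $j$ are the cubes of side $\rho_j$ contained in $Q$. For $x\in Q$, let $S_j(x)$ be the one that contains $x$. If $S'\subset S$ and $S'$ has a higher level than $S$, then $LS'\subset2S$.
\item Attach to each cube $S$ an independent uniform variable $U_S\in[0,1]$.
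\item Let $S$ be a cube of level $j\ge1$ and side $\rho$. Let $\tau_S$ be the first $i$ such that $K_i$ meets $\lambda S$. Let $\cG_S$ be generated by $\cC[\lambda S]$ and the uniform variables of levels less than $j$. The set $K_{\tau_S}$ is $\cG_S$-measurable and avoids the interior of $\lambda S$.
\item Let $m_S^{\rm out}$ and $m_S^{\rm in}$ be the values of $m(x_S)$ associated with $\cC[\lambda S]$ and $\cC[3S]$ respectively. Put $q_S:=P(m_S^{\rm in}\ge\Lambda a(\rho)\mid\cG_S)$.
\item We call $S$ \emph{ready} if $\tau_S<\infty$ and
\begin{equation}\label{ready}
\bP_{x_S}\big(T_{K_{\tau_S}}<T_{\partial(\frac L2S)}\big)\ge\delta,\qquad m_S^{\rm out}\le a(\rho),\qquad q_S\ge p .
\end{equation}
\item We call $S$ \emph{dense} if it is ready, $m_S^{\rm in}\ge\Lambda a(\rho)$ and $U_S\le p/q_S$. Let $k(x)$ be the number of $j\in\{1,\dots,n\}$ for which $S_j(x)$ is dense.
\end{itemize}
Readiness is $\cG_S$-measurable, and so is the density of each larger cube containing $S$. By construction,
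\begin{equation}\label{exactp}
P(S\text{ is dense}\mid\cG_S)=p\,\mathbf 1_{S\text{ is ready}} .
\end{equation}
The next two lemmas say that dense cubes have frequency at least $c\Lambda p$ when vertices are weighted by volume, and at most $Cp$ when they are weighted by $H_x^2$.

\begin{lemma}\label{lemvol}
There exist $\lambda,L,\delta$ and $c_1>0$, depending only on $d$, with the following property. For every $\Lambda\ge1$ there is $p=p(\Lambda)\in(0,1)$ such that for all $x\in Q$,
\[
E^x\big[2^{-k(x)}\big]\le2e^{-c_1\Lambda pn}.
\]
\end{lemma}

\begin{lemma}\label{lemcap}
For these $\lambda,L,\delta$, there exists $C_1$ such that for all $\Lambda$ and $p$,
\[
E\Big[\sum_{x\in Q}H_x^2\,2^{k(x)}\Big]\lesssim e^{C_1pn}R^{\frac{3(d-2)}2}g(0,x_Q)\,g(x_Q,z)^2 .
\]
The constants here do not depend on $\Lambda$ or $p$.
\end{lemma}

\subsection{Proof of Proposition \ref{prop}}
Since $E^x[\phi_x^2]\lesssim1$ and $4^{-k}\le2^{-k}$, Lemma \ref{lemvol} gives
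\[
E\big[\phi_x^2\,2^{-k(x)};x\in\cC\big]=E[\phi_x]\,E^x\big[\phi_x2^{-k(x)}\big]\lesssim g(0,x_Q)\,e^{-c_1\Lambda pn/2}
\]
for $x\in Q$. By the Cauchy--Schwarz inequality and Lemma \ref{lemcap},
\begin{align*}
E\Big[\sum_{x\in Q}H_x\phi_x\Big]&\le E\Big[\sum_{x\in Q}H_x^22^{k(x)}\Big]^{\frac12}E\Big[\sum_{x\in Q\cap\cC}\phi_x^22^{-k(x)}\Big]^{\frac12}\\
&\lesssim e^{(\frac12C_1-\frac14c_1\Lambda)pn}\,R^{\frac{d+2}4+d-2}\,g(0,x_Q)\,g(x_Q,z).
\end{align*}
Choose $\Lambda=\max\{1,4C_1/c_1\}$ and $p=p(\Lambda)$. The exponential factor is then at most $e^{-C_1pn/2}\lesssim R^{-c}$. Decreasing $c$ if necessary, we may take $\zeta=\frac{d+2}4-c\ge1$. \qed

\subsection{Proof of Lemma \ref{lemvol}}
Fix $x\in Q$, write $S_j=S_j(x)$, and assume $n\ge1$. We run a single exploration in stages. Stage $0$ reveals $\cC[3Q]$. For $j\ge1$, stage $j$ consists of three parts:
\begin{itemize}
\item follow the breadth-first search up to step $\tau_{S_j}$ (to its end if $\tau_{S_j}=\infty$), skipping the steps already performed, and call the resulting time $t_1$;
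\item complete $\cC[\lambda S_j]$, and call the resulting time $t_2$;
\item complete $\cC[3S_j]$.
\end{itemize}
Let $\cH_j$ be generated by the stages up to $j$ and the uniform variables of levels up to $j$. Let $y_j$ be the value of $m(x)$ at the end of stage $j$. For a small $\epsilon>0$ chosen below, call the level $j\ge1$ \emph{calm} if
\[
y_{j-1}\le\epsilon\,a(\lambda\rho_j).
\]
We choose the parameters in the order $\epsilon,\lambda,L,\delta$. In Steps 1--3 we fix a calm level $j$ and write $S=S_j$, $\rho=\rho_j$ and $\bar a=a(\lambda\rho)$.

\textbf{Step 1: the state of the exploration at times $t_1$ and $t_2$.} All probabilities in this step are conditional on $\cH_{j-1}$, and the constants depend only on $d$. The set revealed before stage $j$ avoids the interior of $4\lambda S$. For $i=1,2$, we have $m_{t_i}(x)=0$ unless $\cC$ meets $\lambda S$. So Lemma \ref{lemhit} and Harnack's inequality give
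\[
P^x\big(m_{t_i}(x)\le\sqrt\epsilon\,\bar a\big)\le\frac{\sqrt\epsilon\,\bar a}{y_{j-1}}\,P(\cC\cap\lambda S\ne\emptyset)\le C\sqrt\epsilon .
\]
A three-dimensional Bessel process started from $y$ reaches the height $h$ within time $s$ with probability at most $(y^2+3s)/h^2$. We use this twice. First, with $P^x$-probability at least $1-4\epsilon$, the process $m(x)$ does not reach $\sqrt\epsilon\,\bar a$ during stage $j$ before the clock has advanced by $\epsilon^2\bar a^2$. Second, since $s_{t_2}(x)\le C\bar a^2$, we have $P^x(m_{t_2}(x)>\bar a/\epsilon)\le C\epsilon^2$. We can therefore fix $\epsilon=\epsilon(d)$ such that, with $P^x$-probability at least $\frac12$,
\begin{equation}\label{good}
s_{t_1}(x)\ge\epsilon^2\bar a^2\qquad\text{and}\qquad\sqrt\epsilon\,\bar a\le m_{t_2}(x)\le\bar a/\epsilon .
\end{equation}

\textbf{Step 2: \eqref{good} implies that $S$ is ready.} By Harnack's inequality, $m_S^{\rm out}\asymp m_{t_2}(x)$. Since $\bar a=\lambda^{-\frac{d-2}2}a(\rho)$, Lemma \ref{lemhit} allows us to fix $\lambda=\lambda(d)$ so large that \eqref{good} implies
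\begin{equation}\label{die}
c\,a(\rho)\le m_S^{\rm out}\le a(\rho),\qquad P(\cC\cap3S=\emptyset\mid\cG_S)\ge\tfrac12 .
\end{equation}

The set revealed at time $t_1$ is $K_{\tau_S}\cup\cC[3S_{j-1}]$. It avoids the interior of $\lambda S$, and its second part lies outside $\frac L2S$. Hence \eqref{clock} gives
\[
s_{t_1}(x)\le C\bar a^2\,\bP_x\big(T_{K_{\tau_S}}<T_{\partial(\frac L2S)}\big)+Ca(L\rho)^2 .
\]
For all large $L$, the last term is at most $\epsilon^2\bar a^2/2$. By \eqref{good} and Harnack's inequality, the first condition in \eqref{ready} then holds with $\delta=c\epsilon^2$.

It remains to bound $q_S$ from below. Condition on $\cG_S$, and put $K=\cC[\lambda S]$. Let $\Delta\le Ca(\rho)^2$ be the increase of the clock $s(x_S)$ between $\cC[\lambda S]$ and $\cC[3S]$. We have $m_S^{\rm in}=0$ if $\cC$ misses $3S$. So by \eqref{die},
\[
E[\Delta]=\operatorname{Var}(m_S^{\rm in})\ge\tfrac12(m_S^{\rm out})^2\ge c_2\,a(\rho)^2 .
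\]
Let $\theta:=2\Lambda/(c_2a(\rho))$, and let $\widehat P$ be the law of the field shifted by $\theta g_K(\cdot,x_S)$. By the Cameron--Martin formula, its density on the $\sigma$-field of $\cC[3S]$ is
\[
Z=\exp\big(\theta(m_S^{\rm in}-m_S^{\rm out})-\theta^2\Delta/2\big).
\]
The shift is nonnegative, and $\Delta$ is an increasing function of the field, because the set $\cC[3S]$ is. Hence Girsanov's theorem gives
\[
E[m_S^{\rm in}Z]=m_S^{\rm out}+\theta\widehat E[\Delta]\ge\theta E[\Delta]\ge2\Lambda a(\rho).
\]
The variable $m_S^{\rm in}-m_S^{\rm out}$ is an increment of a continuous martingale whose bracket is at most $Ca(\rho)^2$. It is thus sub-Gaussian, and $E[(m_S^{\rm in}Z)^2]\le C(\Lambda)a(\rho)^2$. Since $E[Z]=1$, we obtain
\[
\Lambda a(\rho)\le E\big[m_S^{\rm in}Z;\ m_S^{\rm in}\ge\Lambda a(\rho)\big]\le C(\Lambda)\,a(\rho)\,q_S^{1/2}.
\]
So $q_S\ge p$ for all small enough $p=p(\Lambda)$, and $S$ is ready.

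\textbf{Step 3: ready cubes are often dense under $P^x$.} If $S$ is ready, then $m_{t_2}(x)\lesssim a(\rho)$. If it is also dense, then $y_j\gtrsim\Lambda a(\rho)$. Both bounds follow from Harnack's inequality. Thus \eqref{exactp} shows that when $S$ is ready,
\[
P^x(S\text{ is dense}\mid\cG_S)=\frac{E[y_j;\,S\text{ is dense}\mid\cG_S]}{m_{t_2}(x)}\gtrsim\Lambda p .
\]
Together with Steps 1 and 2, this gives $c_3>0$ such that at every calm level
\begin{equation}\label{often}
P^x(S_j\text{ is dense}\mid\cH_{j-1})\ge q:=c_3\Lambda p .
\end{equation}
We take $p$ so small that $q\le1$.

\textbf{Step 4: half of the levels are calm.} Under $P^x$, we represent the Bessel process $m(x)$ by a three-dimensional Brownian motion $W$ independent of $\phi_0$. Its initial value is at most $C\phi_0a(R)$. The clock at the end of stage $j$ is at most $\sigma_j:=Ca(\rho_j)^2$. Set $\sigma_{-1}:=0$ and
\[
\xi_i:=\sigma_i^{-1/2}\sup_{\sigma_{i-1}\le s\le\sigma_i}\|W_s-W_{\sigma_{i-1}}\|_2 .
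\]
Then $y_j\lesssim\phi_0a(R)+\sum_{i\le j}a(\rho_i)\xi_i$. Since $a(\rho_{i+1})\ge2a(\rho_i)$,
\[
\sum_{j=0}^{n-1}\frac{y_j}{a(\rho_j)}\lesssim\phi_0+\sum_{i=0}^{n-1}\xi_i .
\]
The variables on the right are independent and have uniformly Gaussian tails. Hence there is $C_2$, independent of $L$, such that the left-hand side exceeds $C_2n$ with probability at most $e^{-n}$.

If the level $j$ is not calm, then $y_{j-1}/a(\rho_{j-1})>\epsilon(L/\lambda)^{\frac{d-2}2}$. We now fix $L$, large enough for Step 2 and such that this quantity is at least $2C_2$. Then at least $n/2$ levels are calm, except with $P^x$-probability $e^{-n}$.

\textbf{Conclusion.} Let $k_j$ and $N_j$ be the numbers of dense and calm levels among $1,\dots,j$. By \eqref{often}, $2^{-k_j}(1-q/2)^{-N_j}$ is a $P^x$-supermartingale. Therefore
\[
E^x\big[2^{-k(x)}\big]\le e^{-n}+(1-q/2)^{n/2}\le2e^{-qn/4}. \qquad\qed
\]

\subsection{Proof of Lemma \ref{lemcap}}
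Let $\ell^z$ be the local time of $X$ at $z$, normalized so that $\bE_v[\ell^z_{T_K}]=g_K(v,z)$. Define a measure on paths from $z$ to $z$ by
\[
\mu(\cdot):=\bE_z\int_0^\infty\mathbf 1\{X_{[0,t]}\in\cdot\}\,\mathrm d\ell_t^z .
\]
Let $\nu_i$ be the $\mu$-measure of the paths that hit $K_i$ but not $K_{i-1}$. For a box $A$, let $\nu(A)$ be the sum of $\nu_i$ over the steps $i$ whose edge is contained in $A$.

The following observation will be used twice. Let $A\not\ni0$ be a box, and consider a family of paths that hit some fixed $K_i$, but only in the interior of $A$. Each such path is counted by exactly one $\nu_{i'}$ with $i'\le i$, and the edge of step $i'$ lies in $A$. So the family has $\mu$-measure at most $\nu(A)$.

For a cube $S$ of level at least $1$ and side $\rho$, with $\tau_S<\infty$, put
\[
\eta_S:=g_{K_{\tau_S}}(x_S,z),\qquad w_S:=\rho^{d-2}\eta_S^2 .
\]
We claim that the following bounds hold for every realization of the field:
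\begin{align}
\nu(2S)&\lesssim w_S,\label{nu1}\\
w_S&\lesssim\nu(LS)&&\text{if $S$ is ready},\label{nu2}\\
H_x^2&\lesssim\nu(B_x(1))&&\text{for all }x\in Q.\label{nu3}
\end{align}

\textbf{Proof of \eqref{nu1}.} Write $K=K_{\tau_S}$. By Harnack's inequality, $g_K(\cdot,z)\asymp\eta_S$ on $2S$. By \eqref{hit}, $\bP_z(T_{2S}<T_K)\asymp\rho^{d-2}\eta_S$. All steps inside $2S$ come after $\tau_S$. Hence
\[
\nu(2S)\le\mu(\text{hits }2S,\text{ avoids }K)=\bE_z\big[g_K(X_{T_{2S}},z);\,T_{2S}<T_K\big]\lesssim w_S .
\]

\textbf{Proof of \eqref{nu2}.} Consider the paths that do the following, in order:
\begin{itemize}
\item reach $2S$ before $K$;
\item hit $K$ and return to $2S$, without leaving the interior of $LS$;
\item go back to $z$ while avoiding $K$.
\end{itemize}
The first part has weight at least $c\rho^{d-2}\eta_S$, and the third has weight at least $c\eta_S$. By \eqref{ready} and Harnack's inequality, a Brownian motion from any vertex of $2S$ hits $K$ inside $\frac L2S$ with probability at least $c\delta$. It then returns to $2S$ before reaching $\partial(LS)$ with probability at least $c(L)$. So these paths have measure at least $cw_S$, and the observation above gives \eqref{nu2}.

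\textbf{Proof of \eqref{nu3}.} Suppose that $H_x>0$, and let $r=D(0,x)$. The last-exit decomposition gives $H_x=\sum_wg_{\bK_r}(w,z)$. Here $w$ ranges over the neighbors of $x$ such that the edge $\{x,w\}$ meets $\bK_r$ only at $x$. Consider the paths that first hit $\bK_r$ at $x$, next leave $B_x^\circ(1)$ through such a neighbor $w$, and then go back to $z$ while avoiding $\bK_r$. They have measure $H_x^2/(2d)$, and the observation gives \eqref{nu3}.

\textbf{Summing over the levels.} Let $S$ be a cube of any level, and let $j$ be a higher level. The boxes $LS'$, for $S'\subset S$ of level $j$, lie in $2S$ and have bounded overlap. The same is true of the boxes $B_x(1)$ with $x\in S$. So \eqref{nu2} and \eqref{nu3} give
\begin{equation}\label{overlap}
\sum_{S'\subset S\text{ of level }j}w_{S'}\mathbf 1_{S'\text{ is ready}}\lesssim\nu(2S),\qquad\sum_{x\in S}H_x^2\lesssim\nu(2S).
\end{equation}

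Fix levels $0=j_0<j_1<\dots<j_l\le n$. For a cube $S$ of level $j_i$, let $\mathsf D_S$ be the event that the cubes of levels $j_1,\dots,j_i$ containing $S$ are all dense. Put
\[
\Sigma_i:=\sum_{S\text{ of level }j_i}E[\nu(2S);\mathsf D_S],\qquad\text{so that }\Sigma_0=E[\nu(2Q)].
\]
For $i\ge1$, let $\widehat S$ be the cube of level $j_{i-1}$ containing $S$. Both $w_S$ and $\mathsf D_{\widehat S}$ are $\cG_S$-measurable. Using \eqref{nu1}, \eqref{exactp} and \eqref{overlap} in turn, we get
\[
\Sigma_i\le C\sum_SE[w_S;\mathsf D_S]=Cp\sum_SE\big[w_S\mathbf 1_{S\text{ is ready}};\mathsf D_{\widehat S}\big]\le C_1p\,\Sigma_{i-1}.
\]
By the second bound in \eqref{overlap}, it follows that
\[
E\Big[\sum_{x\in Q}H_x^2\prod_{i=1}^l\mathbf 1_{S_{j_i}(x)\text{ is dense}}\Big]\lesssim\Sigma_l\le(C_1p)^l\,E[\nu(2Q)].
\]
Expanding $2^{k(x)}=\prod_{j=1}^n(1+\mathbf 1_{S_j(x)\text{ is dense}})$, we obtain
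\[
E\Big[\sum_{x\in Q}H_x^22^{k(x)}\Big]\lesssim(1+C_1p)^n\,E[\nu(2Q)].
\]
Finally, $\nu(2Q)\le\mu(\text{hits }2Q)\lesssim R^{d-2}g(x_Q,z)^2$, and $\nu(2Q)=0$ unless $\cC$ meets $2Q$. By Lemma \ref{lemhit} with $K=\{0\}$, this event has probability $O(R^{\frac{d-2}2}g(0,x_Q))$. This completes the proof. \qed

\section{Volume growth and spectral dimension of the IIC}\label{sec5}

Write $d_f:=\frac{d+2}2$ and $V_R:=\sum_{z\in\cC_R\cap\Z^d}\phi_z$. We first show that $V_R$ is large. Typical volumes were found in \cite{CDiic,DPRvol}, but we need a version that is local and has a polynomial error.

\begin{lemma}\label{lemV}
For any $\gamma\in(0,1)$ and $R\ge2$, we have $\PI(V_R\le cR^{(1-\gamma)d_f})\lesssim R^{-c\gamma}$.
\end{lemma}

\begin{proof}
It suffices to find an integer $J=J(d)>50$ such that for all integers $R\geq1$,
\begin{equation}\label{trial}
\PI\big(V_{JR}\ge cR^{d_f}\mid\cC_R\big)\ge c .
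\end{equation}
Indeed, $V_{JR}$ is determined by $\cC_{JR}$ and is nondecreasing in $R$. We may therefore apply \eqref{trial} successively at the radii $J^i\lceil R^{1-\gamma}\rceil\le R/J$, whose number is at least $c\gamma\log R-C$.

Cover $\partial B(10R)$ by $O(1)$ boxes of radius $R$ centered on it. By Lemma \ref{lemhit} and \eqref{far},
\[
P(M_{10R}>0\mid\cC_R)\lesssim M_R\,R^{-\frac{d-2}2}.
\]
So \eqref{iic} gives $\PI(M_{10R}\le\epsilon R^{\frac{d-2}2}\mid\cC_R)\le C\epsilon$, and we fix $\epsilon$ so that $C\epsilon\le\frac12$.

Now condition on $\cC_{10R}$, and suppose that $M:=M_{10R}>\epsilon R^{\frac{d-2}2}$. Let $A:=\{z\in\Z^d:40R\le|z|\le50R\}$, and set
\[
Y:=\sum_{z\in A\cap\cC}\phi_z,\qquad Y':=\sum_{z\in A\cap\cC_{JR}}\phi_z\le V_{JR}.
\]
By \eqref{mean} and \eqref{far}, $E[Y]\asymp R^2M$. Let $m'$ be the function associated with $\cC_{JR}$. The boundary points of $\cC_{JR}$ at which $\phi>0$ lie outside $B(JR)$. So for $z\in A\setminus\cC_{JR}$ we have $m'(z)\le\bE_z[m'(X_{T_{\partial B(JR)}})]$. Using \eqref{mean} and \eqref{far} again,
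\[
E[Y-Y']\lesssim R^dM(JR)^{2-d}.
\]
Thus $E[Y']\gtrsim R^2M$ once $J$ is large. Since $Y$ is the conditional expectation of $\sum_{z\in A}\phi_z$ given $\cC$, we also have
\[
E[Y'^2]\le E[Y^2]\lesssim R^4M^2+R^{d+2}\lesssim R^4M^2 .
\]
By the Paley--Zygmund inequality, $P(Y'\ge cR^{d_f}\mid\cC_{10R})\ge c$. This event is increasing, so \eqref{fkg} gives \eqref{trial}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}: volume growth}
Fix a small $\gamma>0$. Constants may now depend on $\gamma$. For large $R$, put
\[
N:=\lceil R^{1+10\gamma}\rceil,\qquad r:=N^\zeta(N/R)^{d-2}\le R^{\zeta+50\gamma},
\]
and let $V_R'$ be the sum of $\phi_z$ over the vertices $z\in\cC_R$ with $D(0,z)>r$. By \eqref{mean} and \eqref{tail},
\[
E[V_R']\lesssim R^2(R/N)^{d-2}\le R^{2-10\gamma}.
\]
The events $\{D(0,z)>r\}$ are decreasing, so \eqref{fkg} gives $\EI[V_R'\mid\cC_R]\le E[V_R'\mid\cC_R]$. Combining this with \eqref{iic}, we get
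\[
\EI\big[V_R';\,M_R\le R^{\frac{d-2}2+\gamma}\big]\lesssim R^{d_f-9\gamma}.
\]
By \eqref{iic} and Gaussian tail bounds, the events $\{M_R>R^{\frac{d-2}2+\gamma}\}$ and $\{\max_{z\in\cC_R\cap\Z^d}\phi_z>R^\gamma\}$ have $\PI$-probability $O(R^{-1})$. Together with Markov's inequality and Lemma \ref{lemV}, this shows that with $\PI$-probability at least $1-CR^{-c}$,
\[
|\mathcal B(R^{\zeta+50\gamma})|\ge R^{-\gamma}(V_R-V_R')\ge R^{-\gamma}\big(R^{d_f-4\gamma}-R^{d_f-8\gamma}\big)\ge R^{d_f-6\gamma}.
\]
Apply the Borel--Cantelli lemma along $R=2^i$, use the monotonicity of $|\mathcal B(\cdot)|$, and let $\gamma\to0$. This proves \eqref{main3}.

\subsection{Proof of Theorem \ref{thm2}: return probabilities}
The remaining argument is standard. Let $p_k(x,y)$ be the transition probabilities of the walk on the IIC, and let $y\in\mathcal B(r)$. The effective resistance from $0$ to $y$ is at most $r$. So the expected number of visits to $0$ before hitting $y$ is at most $2dr$. By the strong Markov property and reversibility,
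\[
\sum_{k\le2n}p_k(0,0)\le2dr+\sum_{k\le2n}p_k(y,0)\le2dr+2d\sum_{k\le2n}p_k(0,y).
\]
We average over $y\in\mathcal B(r)$ and use that $p_{2k}(0,0)$ is nonincreasing in $k$. This gives
\[
p_{2n}(0,0)\lesssim\frac rn+\frac1{|\mathcal B(r)|}.
\]
For $0<\kappa<\frac{d+2}{2\zeta}$, take $r=n^{1/(\kappa+1)}$. By \eqref{main3}, almost surely $p_{2n}(0,0)\lesssim n^{-\kappa/(\kappa+1)}$ for all large $n$. Letting $\kappa\uparrow\frac{d+2}{2\zeta}$ proves \eqref{main4}. \qed

\appendix
\section{Proof of Lemma \ref{lemhit}}\label{app}

Besides \eqref{onearm}, we use two known results.
\begin{enumerate}
\item[(a)] \cite[Proposition 2.1]{Lupu}. For the GFF with zero boundary condition on $K$, the field $\phi^2/2$ is the occupation field of the loop soup of intensity $\frac12$ in $\Zt\setminus K$, and the sign clusters are the loop clusters. Given the occupation time $t$ at a vertex, the loops through this vertex form a Poisson process of excursions with intensity proportional to $t$, independent of the other loops (see \cite{Werner}).
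\item[(b)] \cite[(18)]{LW}. Give the GFF nonnegative boundary values on two disjoint compact sets $K$ and $K'$. Let $h$ be harmonic off $K\cup K'$, equal to $\phi$ on $K'$, and equal to $0$ on $K$ and at infinity. Then $K$ and $K'$ are joined by a path on which $\phi>0$ with probability
\[
1-\exp\Big(-2\sum_{y\in\partial K}\phi_y\,\partial h(y)\Big),
\]
where $\partial h(y)$ is the sum of the derivatives of $h$ in the directions leaving $K$ at $y$.
\end{enumerate}

We first record a weighted form of \eqref{onearm}. Let $\mathsf A$ be the event that the sign cluster of a vertex $w$ reaches distance $\rho$ from $w$. Let $f(t)$ be its probability given $\phi_w^2/2=t$. In the description (a), $\mathsf A$ occurs if and only if it occurs after deleting all but one suitably chosen excursion from $w$. Hence $f$ is nondecreasing and subadditive, so that $f(t)\le\lceil t\rceil f(1)\lesssim\lceil t\rceil\,\mathbb P(\mathsf A)$. By \eqref{onearm},
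\begin{equation}\label{weighted}
\mathbb E[|\phi_w|;\mathsf A]\lesssim a(\rho).
\end{equation}
By (a), this bound remains true with a zero boundary condition on any set $K$.

From now on we condition on $\cF$, and we write $U=B_x(\rho)$ and $U'=B_x(2\rho)$. We may assume $m(x)\le a(\rho)$, since otherwise there is nothing to prove. Reveal the field on the union $\mathcal N$ of $U$ and the closures of the negative clusters that meet $U$. The boundary values on $K\cup\mathcal N$ are then nonnegative, and those on $\mathcal N\setminus U$ vanish. Let $h$ be as in (b) with $K'=\mathcal N$, and reset it to $0$ on $\mathcal N\setminus U$. If $\cC$ meets $U$, then $K$ and $\mathcal N$ are joined by a positive path. So
\begin{equation}\label{A2}
P(\cC\cap U\ne\emptyset)\le2E\Big[\sum_{y\in\partial K}\phi_y\,\partial h(y)\Big].
\end{equation}

Let $w\in\partial U'$ be a vertex. If $w\notin\mathcal N$, then $h(w)$ is at most the conditional mean of $\phi_w$ given $\mathcal N$. Therefore
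\[
E[h(w)]\le E[\phi_w;\,w\notin\mathcal N]=m(w)+E[|\phi_w|;\,w\in\mathcal N].
\]
The last term is the mean of a decreasing function of the field. It can only increase when the boundary values on $K$ are replaced by $0$, so it is $O(a(\rho))$ by \eqref{weighted}. Since $m(w)\asymp m(x)\le a(\rho)$, we get $E[h(w)]\lesssim a(\rho)$.

For $v\notin U'$, the strong Markov property gives $h(v)\le\bE_v[h(X_{T_{U'}});\,T_{U'}<T_K]$. By \eqref{hit}, the mean of the right-hand side is at most $Ca(\rho)\rho^{d-2}g_K(v,x)$. All these functions vanish on $K$, so their derivatives at $\partial K$ satisfy the same inequalities. Inserting this into \eqref{A2} and using the Poisson formula $m(x)=\sum_{y\in\partial K}\phi_y\,\partial g_K(\cdot,x)(y)$, we conclude that
\[
P(\cC\cap U\ne\emptyset)\lesssim a(\rho)\rho^{d-2}m(x)=m(x)/a(\rho). \qquad\qed
\]

\end{document}
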